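\documentclass{amsart}
\usepackage{amssymb}
\newenvironment{st}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\lv}{\mathfrak l}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathbb O}\newcommand{\cO}{\mathcal O}\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}\newcommand{\E}{\mathcal E}\newcommand{\Y}{\mathcal Y}
\newcommand{\bc}{\mathbf c}\newcommand{\hW}{\widehat W}
\newcommand{\Lk}{L(k\Lambda_0)}\newcommand{\Nk}{N(k\Lambda_0)}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Lie}{Lie}
\title{Irreducible modules for simple affine vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Lk$ be the simple affine vertex operator algebra of an arbitrary simple
Lie algebra at an arbitrary noncritical level $k$. We determine all irreducible
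$\Lk$--modules in the category $\cO$, in terms of a nilpotent orbit attached to
the highest weight. We also show that the $\Lk$--modules in the category $\cO$
are all completely reducible if and only if $k$ is admissible.
\end{abstract}
\maketitle

\section{Introduction}

Let $\g$ be a simple complex Lie algebra and $\Lk$, $k\ne-h^\vee$, its simple
affine vertex operator algebra. For $\g=sp_{2\ell}$ and $k=n-\frac32$, $n\ge1$,
D.~Adamovi\'c \cite{A} listed the irreducible $\Lk$--modules in the category
$\cO$ and proved complete reducibility. T.~Arakawa \cite{Ar} extended both
statements to all admissible levels, as conjectured in \cite{AM}.

At non-admissible levels, lists of modules have been computed in particular
cases (cf.\ \cite{ArM}, \cite{APV}, \cite{ADFLM}). Shan, Yan and Zhao
\cite[Conjecture 5.2.1]{SYZ} conjectured, for simply laced $\g$ and integer
levels, that the irreducible modules in the block of $\Lk$ are indexed by a
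left cell. This was proved for $D_\ell$ at level $-1$ (cf.\ \cite{Ji},
\cite{Ja}). For general $k$, the weights of the generators of the maximal ideal
were found in \cite{JSW} and the quasi-lisse levels in \cite{ADS}.

Here we treat all $\g$, all noncritical levels and all highest weights. The only
case needing proof is $\kappa=k+h^\vee\in\Q_{>0}$. Let $L_\nu$ be the irreducible
module of level $k$ whose highest weight has finite part $\nu-\rho$. We attach to
$\nu$ a nilpotent orbit $\OO(\nu)$ in $\g$ or in its Langlands dual (Sections 1
and 2). Our main result (Theorem 6.4) says that
\[
\dim\OO(\nu)\le\#\{\alpha\in\Delta\mid(\rho,\alpha)\notin\kappa\Z\},
\]
\emph{with equality exactly when $L_\nu$ is an $\Lk$--module}, and that complete
reducibility fails at every non-admissible level. It contains the classifications
of \cite{A} and \cite{Ar} and the parametrization of irreducible modules
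conjectured in \cite{SYZ}.

We first classify the modules with integral $\nu$, using twisting functors and
intertwining operators (Sections 3 and 4). The model for this part is the
Joseph--Vogan description of primitive ideals by left cells \cite{V}. Next we
replace the polynomial equations of \cite{A} by differential equations for
characters (Section 5). Such equations and their modular covariance go back to
\cite{Z}; for versions with Cartan variables and their use in finding highest
weights see \cite{PW}, \cite{AEL}. We apply them to suitable infinite sums of
characters, for which $\tau\mapsto-1/\tau$ turns arbitrary weights into integral
ones (Section 6). No formula for a singular vector is needed.

We recall that related work of G.~Dhillon and J.~F\ae rgeman on affine cells has
been announced. We have not seen it and do not use it.

\section{Affine Lie algebra and its weights}

Let $\h,\Delta,W,\rho,P,Q,Q^\vee$ have their usual meaning for $\g$. We identify
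$\h$ with $\h^*$ by the form in which long roots have square length $2$. Let
$\widehat\g=\g\otimes\C[t,t^{-1}]+\C K+\C d$, with simple roots $\alpha_i$, simple
reflections $r_i$ and Chevalley generators $e_i,f_i$, $0\le i\le\ell$. Write
$x(n)=x\otimes t^n$. Unless otherwise stated, $\kappa=k+h^\vee\in\Q_{>0}$.

For $\nu\in\h^*$ let $M_\nu$ and $L_\nu$ be the Verma module and the irreducible
module with highest weight
\[
k\Lambda_0+\nu-\rho-\frac{(\nu,\nu)-(\rho,\rho)}{2\kappa}\,\delta .
\]
On them $-d$ is the Sugawara operator $L_0$, and $L_\rho=\Lk$. Up to a shift of
$d$, the $L_\nu$ are all the irreducible modules of level $k$ in $\cO$.

The dot action of the affine Weyl group becomes the usual action of
$\hW=W\ltimes\kappa Q^\vee$ on $\nu$. For a real root $\gamma=\alpha+n\delta$ put
$\langle\nu,\gamma^\vee\rangle=2((\nu,\alpha)+n\kappa)/(\alpha,\alpha)$. The
integral Weyl group $W_\nu$ is generated by the reflections in those $\gamma$ for
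which this number is an integer. The positive roots make it a Coxeter group.

Let $\alpha^*$ be the positive multiple of $\alpha\in\Delta$ defined by
$\Z\alpha^*=\Z\alpha\cap\Z\kappa\alpha^\vee$. The $\alpha^*$ form a root system
$\Delta^*$ proportional to $\Delta$ or to $\Delta^\vee$. Put
\[
Q^*=\Z\Delta^*,\qquad
\Delta^*_\nu=\{\alpha^*\mid(\nu,\alpha^*)\in\kappa\Z\},\qquad
Q^*_\nu=\Z\Delta_\nu^* .
\]
Some $\alpha+n\delta$ is integral for $\nu$ if and only if
$\alpha^*\in\Delta^*_\nu$. Thus $W_\nu\cong\overline W_\nu\ltimes Q^*_\nu$ is an
affine Weyl group, where $\overline W_\nu\subset W$ is the Weyl group of
$\Delta^*_\nu$. For $\nu\in P$ it equals $W_0:=W\ltimes Q^*$.

The linkage classes $B_\nu=W_\nu\nu\subset\nu+Q$ partition $\h^*$ and are permuted
by $\hW$. The stabilizer of $\nu$ in $\hW$ is generated by reflections, so it lies
in $W_\nu$. Hence
\begin{equation}\tag{1.1}
B_\nu\cap(\nu+\kappa Q^\vee)=\nu+Q_\nu^* .
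\end{equation}
Each $B_\nu$ contains a unique dominant element $\nu^+$, that is, one with
$\langle\nu^+,\gamma^\vee\rangle\notin\Z_{<0}$ for all real $\gamma>0$. Let $w_\nu$
be the longest element of $W_\nu$ with $w_\nu\nu^+=\nu$. Then $w_{\nu^+}$ is the
longest element of a finite standard parabolic subgroup, and
\[
l(w_{\nu^+})=\#\{\alpha\in\Delta_+\mid(\nu,\alpha)\in\kappa\Z\}.
\]
The level $k$ is admissible if and only if $w_\rho=1$.

\begin{st}{Theorem 1 {\rm(Kashiwara--Tanisaki \cite{KT})}}
We have $[M_\mu:L_\nu]=0$ for $\mu\notin B_\nu$, and
$[M_{x\nu^+}:L_\nu]=P_{x,w_\nu}(1)$ for $x\in W_\nu$, where $P_{x,w}$ are the
Kazhdan--Lusztig polynomials of $W_\nu$.
\end{st}

The same formula holds for finite dimensional reductive Lie algebras
(cf.\ \cite{So}).

Let $\F$ be the $\hW$--module of all functions on $\h^*$. It is the dual of the
vector space with basis $[\nu]$, $\nu\in\h^*$. By Theorem 1 the sums
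\[
b_\nu=\sum_\mu[M_\mu:L_\nu]\,[\mu]
\]
are finite and form another basis. Define $c_\nu\in\F$ by
$\ch L_\nu=\sum_\mu c_\nu(\mu)\ch M_\mu$. Every $c\in\F$ equals the pointwise
finite sum $\sum_\nu c(b_\nu)c_\nu$. For $X\subset\h^*$ put
\[
\F(X)=\{c\in\F\mid c(b_\nu)=0\text{ for all }\nu\notin X\}.
\]
Membership in $\F(X)$ can be tested on each linkage class separately. We call $X$
\emph{stable} if $\F(X)$ is $\hW$--invariant.

\section{Cells and nilpotent orbits}

Let $G$ be a connected reductive group with maximal torus $T$ and root system $R$,
and let $W_a=W(R)\ltimes\Z R$. The elements $C_w=\sum_xP_{x,w}(1)x$ form a basis of
$\C[W_a]$ with nonnegative structure constants. Write $w\le_Ly$ if $C_w$ occurs in
some $C_xC_y$, and $w\le_{LR}y$ if it occurs in some $C_xC_yC_{x'}$. The
equivalence classes are the left and the two-sided cells. Each left cell gives a
subquotient of the left regular module, its cell module.

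For a two-sided cell $\bc$ let $\I_\bc$ be the ideal spanned by the $C_y$ with
$y\not\ge_{LR}\bc$. A simple module $E$ is \emph{attached to} $\bc$ if $\I_\bc E=0$
and $C_wE\ne0$ for some $w\in\bc$. This determines $\bc$. Let $a$ be Lusztig's
$a$--function. We need the following three known results.

\begin{st}{Theorem 1 {\rm(Lusztig \cite[I, II, IV 4.8]{L}, Lusztig--Xi \cite{LX})}}
\begin{enumerate}
\item We have $w\sim_{LR}w^{-1}$. If $w\le_{LR}y$, then $a(w)\ge a(y)$. If
$w\le_Ly$ and $a(w)=a(y)$, then $w\sim_Ly$. If $w$ is the longest element of a
finite standard parabolic subgroup, then $a(w)=l(w)$.
\item Every two-sided cell meets a finite standard parabolic subgroup.
\item Every left cell contains an element $w$ with $rw>w$ for all simple
reflections $r\in W(R)$.
\end{enumerate}
\end{st}

For an irreducible representation $E$ of a Weyl group let $\OO_E$ be its orbit
under the Springer correspondence, normalized so that the sign representation gives
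the regular orbit.

\begin{st}{Theorem 2 {\rm(Lusztig \cite[III 3.4, IV 4.2, 4.8, \S5, 8.1]{L},
Kato \cite{Ka}, Bezrukavnikov \cite{B})}}
There is a bijection $\bc\mapsto\OO_\bc$ from two-sided cells to nilpotent orbits
in $\Lie G$ with the following properties.
\begin{enumerate}
\item $\dim\OO_\bc=|R|-2a(\bc)$.
\item $\bc\le_{LR}\bc'$ if and only if $\OO_\bc\subset\overline{\OO_{\bc'}}$.
\item A left cell in $\bc$ is finite if and only if $\OO_\bc$ is distinguished.
\item Let $s\in T$, let $W_s$ be the Weyl group of $Z_G(s)^\circ$, and let $E$ be
an irreducible $W_s$--module. Then
$I(s,E)=\operatorname{Ind}_{W_s\ltimes\Z R}^{W_a}(E\otimes s)$ is a direct sum of
simple modules attached to the cell with orbit $G\cdot\OO_E$.
\end{enumerate}
\end{st}

The case $s=1$ of (4) characterizes the bijection.

\begin{st}{Theorem 3 {\rm(Bezrukavnikov--Ostrik \cite[Theorems 1, 2, 4]{BO},
Lusztig \cite[II 2.4, III 3.4]{L})}}
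Let $G$ be simple and simply connected, $\bc$ a two-sided cell of the extended
affine Weyl group, and $J_\bc=\bigoplus_{w\in\bc}\C t_w$ its asymptotic algebra.
Identify the two-sided cell module with $J_\bc$ by $(-1)^{l(w)}C_w\mapsto t_w$.
\begin{enumerate}
\item The group algebra acts on the left through a homomorphism $\phi$ to $J_\bc$.
The pullback by $\phi$ of a simple $J_\bc$--module has a composition factor
attached to $\bc$.
\item $J_\bc$ is the convolution algebra of $F$--equivariant vector bundles on the
square of a finite centrally extended $F$--set, where $F$ is the reductive
centralizer of a point of $\OO_\bc$. The $t_w$ are the irreducible bundles.
\item The character of a $G/Z(G)$--module $V$, viewed as a central element of the
group algebra, acts as tensor multiplication by $V|_F$.
\end{enumerate}
\end{st}

\begin{st}{Lemma 4}
Let $\mathcal M$ be a finitely generated $W_a$--module which has the module of a
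left cell $\Gamma\subset\bc$ as a subquotient. Then $\mathcal M$ has a finite
dimensional quotient on which translations act unipotently and which has a
composition factor attached to $\bc$.
\end{st}

\begin{proof}
We first find a simple subquotient $E$ of the cell module which is attached to
$\bc$ and trivial on translations. We may assume that $R$ is irreducible. We may
also pass to the extended group: its left cell module is induced from that of
$\Gamma$, and conjugation does not change a module trivial on translations.

The left cell module is then a nonzero left ideal of $J_\bc$ spanned by some
$t_w$. Taking the ranks of a bundle at all points defines a homomorphism from
$J_\bc$ to a matrix algebra which kills no $t_w$. So the image of our left ideal is
a nonzero finite dimensional $J_\bc$--module. The character of each $V$ acts on it
by $\dim V$, hence translations act unipotently. Theorem 3(1) now gives $E$.

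Write $E=A/A'$ with $A'\subset A\subset\mathcal M$, and let $\mathfrak m$ be the
augmentation ideal of $\C[\Z R]$. By the Artin--Rees lemma,
$\mathfrak m^n\mathcal M\cap A\subset\mathfrak mA\subset A'$ for large $n$. The
quotient $\mathcal M/\mathfrak m^n\mathcal M$ is as required.
\end{proof}

We return to the groups $W_\nu$.

\begin{st}{Lemma 5}
Let $X$ be stable and $\nu\in\h^*$.
\begin{enumerate}
\item The $w_\mu$, $\mu\in B_\nu$, are the elements $w\le_Lw_{\nu^+}$. If $\nu\in X$,
$\mu\in B_\nu$ and $w_\nu\le_Lw_\mu$, then $\mu\in X$.
\item Let $\I\subset\C[W_\nu]$ be a two-sided ideal spanned by some of the $C_w$.
A function $c$ on $B_\nu$ is killed by $\I$ if and only if $c(b_\mu)=0$ whenever
$C_{w_\mu}\in\I$.
\item If $\nu\in X$ and $y\sim_{LR}w_\nu$, then $C_y\F(X\cap B_\nu)\ne0$.
\end{enumerate}
\end{st}

\begin{proof}
By Theorem 1.1, $b_\mu\mapsto C_{w_\mu}$ identifies the span $\C[B_\nu]$ with the
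left ideal $\C[W_\nu]C_{w_{\nu^+}}$. The $b_\mu$ with $\mu\notin X$ span a
submodule, which gives (1). The ideal $\I$ is invariant under $x\mapsto x^{-1}$,
and $\I\,\C[B_\nu]$ is spanned by the $b_\mu$ with $C_{w_\mu}\in\I$. This gives (2).
For (3) choose $x,x'$ such that $C_{w_\nu}$ occurs in $C_xC_{y^{-1}}C_{x'}$. By
positivity $c_\nu(C_xC_{y^{-1}}C_{x'}[\nu^+])>0$, so $C_yC_{x^{-1}}c_\nu\ne0$.
\end{proof}

Let $G^*$ be the adjoint group with root system $\Delta^*$ and maximal torus
$\operatorname{Hom}(Q^*,\C^\times)$. Put
\[
\chi_\nu(\mu)=e^{-2\pi i(\nu,\mu)/\kappa}\quad(\mu\in P),\qquad
s_\nu=\chi_\nu|_{Q^*},\qquad H_\nu=Z_{G^*}(s_\nu)^\circ .
\]
The root system of $H_\nu$ is $\Delta^*_\nu$. So Theorem 2 assigns to the two-sided
cell of $w_\nu$ in $W_\nu$ a nilpotent orbit $\mathbf o(\nu)\subset\Lie H_\nu$. We
define
\[
\OO(\nu)=G^*\cdot\mathbf o(\nu),\qquad\OO_k=\OO(\rho^+).
\]
Let $\bc_k\subset W_0$ be the two-sided cell of $w_{\rho^+}$. Its orbit is $\OO_k$,
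and
\[
\dim\OO_k=\#\{\alpha\in\Delta\mid(\rho,\alpha)\notin\kappa\Z\}.
\]

\section{Modules for the vertex operator algebra $\Lk$}

Let $\Nk$ be the universal affine vertex operator algebra and $N^1$ its maximal
ideal. A module of level $k$ in $\cO$ is an $\Lk$--module if and only if the fields
$Y(v,z)$, $v\in N^1$, vanish on it. Put
\[
X_k=\{\nu\in\h^*\mid L_\nu\text{ is an $\Lk$--module}\}.
\]
The next lemma is the argument of \cite[Proposition 4.2]{A}.

\begin{st}{Lemma 1}
Let a quotient $V$ of $\Nk$ act on $L_\nu$, and let $U\subset V$ be a graded
$\g[t]$--submodule. If the modes of $U$ of $\widehat\h$--weight zero kill the
highest weight vector $v_\nu$, then all modes of $U$ kill $L_\nu$.
\end{st}

\begin{proof}
The span $\overline U$ of the modes is $\operatorname{ad}\widehat\g$--invariant.
Hence $\overline UL_\nu=U(\widehat{\mathfrak n}_-)\overline Uv_\nu$ is a submodule,
and it does not contain $v_\nu$.
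\end{proof}

Let $\cO_k$ consist of the modules in $\cO$ all of whose irreducible subquotients
are among the $L_\nu$. For $M\in\cO_k$ put $c_M=\sum[M:L_\nu]c_\nu$. Let
$\lv\supset\widehat\h$ be the Levi subalgebra given by a proper subset of the
simple roots. Since $\operatorname{Re}(\nu,\nu)/\kappa\to+\infty$ quadratically
along each coset of $Q$, the eigenspaces in $M$ of the center of $\lv$ are
$\lv$--modules of finite length.

We use Arkhipov's twisting functors (cf.\ \cite{AS}). Let $M$ be a weight module on
which $e_i$ is locally nilpotent. Let $Z_iM$ be the kernel of $M\to M[f_i^{-1}]$,
and let $T_iM$ be the cokernel, twisted by the standard automorphism of
$\widehat\g$ lifting $r_i$.

\begin{st}{Lemma 2}
\begin{enumerate}
\item For $A\subset M$ there is an exact sequence
$Z_i(M/A)\to T_iA\to T_iM\to T_i(M/A)\to0$.
\item $T_i(\E\otimes M)\cong\E\otimes T_iM$ for every integrable module $\E$.
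\item $T_i$ preserves $\cO_k$, and $c_{T_iM}=r_ic_M+c_{Z_iM}$.
\item $T_iM_\nu\cong M_{r_i\nu}$ if $\langle\nu,\alpha_i^\vee\rangle\notin\Z_{<0}$.
\item If $M\in\cO_k$ is an $\Lk$--module, so is $T_iM$.
\end{enumerate}
\end{st}

\begin{proof}
Localization is exact and commutes with tensoring by $\E$, and a module integrable
for $e_i,f_i$ is isomorphic to its twist. This gives (1) and (2).

Let $\lv$ correspond to $\alpha_i$. The character identity in (3) holds for Verma
modules and finite dimensional modules of $\lv$. By additivity of
$\ch T_i-\ch Z_i$ it holds for each eigenspace of the center of $\lv$, hence for
$M$. It shows that $T_iM\in\cO_k$, because the highest weights of the $M_\mu$ in
one coset of the affine root lattice are bounded above. Statement (4) holds for
$sl_2$ and follows by parabolic induction.

For (5), let $u$ be a mode of $N^1$. The $(\operatorname{ad}f_i)^ju$ are
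combinations of such modes and vanish for large $j$. Thus for $m\in M$ and $n\gg r$,
\[
f_i^nuf_i^{-r}m=\sum_j\binom nj\big((\operatorname{ad}f_i)^ju\big)f_i^{n-j-r}m=0 .
\]
So the smooth module $M[f_i^{-1}]$ is an $\Lk$--module. The twist is by an
automorphism of $\g$, composed for $i=0$ with a spectral flow. Both preserve
$\Lk$--modules \cite{Li}.
\end{proof}

Statements (3) and (5) give the following.

\begin{st}{Corollary 3}
The set $X_k$ is stable.
\end{st}

\section{Classification for integral weights}

By a loop module we mean $\E=E\otimes t^b\C[t,t^{-1}]$, where $E$ is a finite
dimensional $\g$--module and $b\in\C$.

\begin{st}{Proposition 1}
Let $\mu,\nu\in P$. If $L_\mu$ is a subquotient of $\E\otimes L_\nu$ for a loop
module $\E$, then $w_\nu\le_{LR}w_\mu$.
\end{st}

\begin{proof}
Let $\bc$ be the cell of $w_\nu$, and put $\I^x=x\I_\bc x^{-1}$ for $x\in\hW$.
After $x$ is multiplied by an element of $W_0$, conjugation by $x$ is an isomorphism
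of Coxeter groups from $W_0$ to the integral Weyl group of the coset $xP$. It is
inner on linear parts. By Theorem 2.2(4), $\I^x$ is therefore the ideal defined by
the cell with orbit $\OO_\bc$, so it depends only on $xP$.

Let $X$ be the set of $\eta\in xP$, $x\in\hW$, with $\I^xc_\eta=0$. By Lemma
2.5(2), $\nu\in X$, and $\F(X)$ consists of the functions on $\hW P$ whose
restriction to each $xP$ is killed by $\I^x$. So $X$ is stable.

Let $\mathcal C$ be the class of $M\in\cO_k$ with $c_M\in\F(X)$. It is preserved by
the $T_i$, by Lemma 3.2(3). Let $X'$ be the set of $\eta$ such that $L_\eta$ is a
subquotient of some $\E\otimes M$, $M\in\mathcal C$. By Lemma 3.2(1),(2), every
irreducible subquotient of $T_iL_\eta$ is then a subquotient of $\E\otimes M$ or of
$\E\otimes T_iM$. So $X'$ is stable too, and $\mu\in X'$.

Suppose that $C_{w_\mu}\in\I_\bc$. Choose $y\sim_{LR}w_\mu$ in a finite standard
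parabolic subgroup $W_K$ of $W_0$. Then $C_y\in\I_\bc$, and by Lemma 2.5(3)
\begin{equation}\tag{4.1}
C_y\F(X'\cap P)\ne0 .
\end{equation}
The group $W_K$ is the stabilizer in $W_0$ of a real point of $\h^*$. Choose
$x\in\hW$ moving this point into the closed fundamental alcove of $\hW$. The
stabilizer in $\hW$ of the image is the Weyl group $W_\lv$ of a finite dimensional
standard Levi subalgebra $\lv$. The group $W'=xW_Kx^{-1}$ is the integral Weyl
group for $\lv$ of the coset $xP$. The ideal $\mathcal J=\I^x\cap\C[W']$ is spanned
by Kazhdan--Lusztig elements of $W'$. The choice of simple roots of $W'$ does not
matter here, since all choices are conjugate.

Consider $\lv$--modules of finite length in $\cO$, of level $k$ and with
$\h$--weights in $xP$. Call such a module small if $\mathcal J$ kills the product
of its character with the Weyl denominator of $\lv$. By Lemma 2.5(2) for $\lv$, a
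module is small if and only if all its composition factors are. Tensoring with a
finite dimensional $\lv$--submodule of $\E$ preserves smallness, since it multiplies
the character by a $W_\lv$--invariant element.

The affine denominator is the denominator of $\lv$ times an invertible
$W_\lv$--invariant series. So for $M\in\cO_k$ with $\h$--weights in $xP$, we have
$\mathcal Jc_M=0$ if and only if all $\lv$--composition factors of $M$ are small.
This holds when $M\in\mathcal C$. As $\E$ is a direct sum of finite dimensional
$\lv$--modules with $\h$--weights in $P$, it also holds for $L_\eta$,
$\eta\in X'\cap xP$. Thus $xC_yx^{-1}\in\mathcal J$ kills
$\F(X'\cap xP)=x\F(X'\cap P)$, contrary to (4.1).
\end{proof}

\begin{st}{Lemma 2}
Let the top component $E$ of $L_\mu$ be finite dimensional. Let a quotient $V$ of
$\Nk$ act faithfully on $L_\mu$, and let $S\cong L_\sigma$ be an irreducible
submodule of $V$. Then $w_\mu\sim_{LR}w_\sigma$, and $\sigma\in X_k$ implies
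$\mu\in X_k$.
\end{st}

\begin{proof}
For $e\in E$ and $w\in S$ put
\[
\Y(e,z)w=\sum_n\Y_n(e)w\,z^{-n}=e^{zL_{-1}}Y(w,-z)e .
\]
This is the restriction of an intertwining operator \cite{FHL}, and it is nonzero
by Lemma 3.1. Since $t\g[t]E=0$, we have $[x(m),\Y_n(e)]=\Y_{m+n}(xe)$. So $L_\mu$
is a quotient of $\E\otimes S$ for a loop module $\E$. The transposes of the
$\Y_{-n}(e)$ under the contravariant forms satisfy the same relations, with $E$
twisted by the Chevalley involution. So $S$ is a quotient of some
$\E'\otimes L_\mu$. Proposition 1 gives $w_\mu\sim_{LR}w_\sigma$.

Let $\sigma\in X_k$ and $v\in N^1$. For large $r$, locality gives
\[
(z_1-z)^rY(v,z_1)\Y(e,z)w=(z_1-z)^r\Y(e,z)Y(v,z_1)w=0 .
\]
The powers of $z$ on the left are bounded below, so the factor $(z_1-z)^r$ can be
cancelled. The vectors $\Y_n(e)w$ span $L_\mu$, hence $\mu\in X_k$.
\end{proof}

\begin{st}{Theorem 3}
For $\mu\in P$ the following statements are equivalent:
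\begin{enumerate}
\item $\mu\in X_k$;
\item $w_\mu\in\bc_k$;
\item $a(w_\mu)\le a(\bc_k)$.
\end{enumerate}
In particular, $a(w_\mu)\ge a(\bc_k)$ for all $\mu\in P$.
\end{st}

\begin{proof}
By Corollary 3.3 and Lemma 2.5(1), within a linkage class each statement depends
only on the left cell of $w_\mu$. By Theorem 2.1(3) we may assume that
$r_iw_\mu>w_\mu$ for $1\le i\le\ell$. Then $w_\mu^{-1}\alpha_i>0$. Since $w_\mu$ is
longest in its coset, the reflection in this root does not fix $\mu^+$. So
$\langle\mu,\alpha_i^\vee\rangle>0$, and the top component $E$ of $L_\mu$ is finite
dimensional.

If $\mu\in X_k$, Lemma 2 with $V=S=\Lk$ gives $w_\mu\sim_{LR}w_\rho$. So all of
$X_k\cap P$ gives a single two-sided cell. This cell is $\bc_k$, because
$\rho^+\in X_k$. Thus (1) implies (2), and clearly (2) implies (3).

Assume (3), and let $V$ be the quotient of $\Nk$ acting faithfully on $L_\mu$. A
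singular vector of $V$ generates an irreducible $\g$--module $U$ killed by
$t\g[t]$. By Lemma 3.1 the zero modes embed $U$ into $\operatorname{End}E$. Since
$U$ determines the conformal weight of the vector, these conformal weights are
bounded. A singular vector of the largest conformal weight generates an irreducible
submodule $S\cong L_\sigma$, with $\sigma\in B_\rho$.

By Lemma 2, $a(w_\sigma)\le a(w_{\rho^+})$. Since $w_\sigma\le_Lw_{\rho^+}$, Theorem
2.1(1) gives $w_\sigma\sim_Lw_{\rho^+}$. Hence $\sigma\in X_k$, and $\mu\in X_k$ by
Lemma 2.
\end{proof}

The special case $w_\rho\in\bc_k$ was obtained by another method in \cite{JSW}.

\section{Solutions of some differential equations}

Let $\operatorname{Im}\tau>0$, $q=e^{2\pi i\tau}$ and $\xi\in\h$, and let
$\mathcal R$ be the field of meromorphic functions of $(\tau,\xi)$. We view
characters as traces of $e^\xi q^{L_0}$, so that $e^{-\delta}=q$. Let $\Omega$ be
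the domain $|e^{-\alpha_i}|<1$, $0\le i\le\ell$. Put
\begin{gather*}
\vartheta(u)=(e^{u/2}-e^{-u/2})\prod_{n\ge1}
\frac{(1-q^ne^u)(1-q^ne^{-u})}{(1-q^n)^2},\\
\Pi=\prod_{\alpha\in\Delta_+}\vartheta(\alpha(\xi)),\qquad
E_\nu=e^{(\nu,\xi)+\pi i\tau(\nu,\nu)/\kappa}.
\end{gather*}
Then $\ch M_\nu=E_\nu/\Pi$, up to a nonzero factor depending only on $\tau$. Put
\[
g_0(u)=\frac{\vartheta'(u)}{\vartheta(u)},\qquad
g_\alpha(u)=\frac{\vartheta(u-\alpha(\xi))}{\vartheta(u)\vartheta(-\alpha(\xi))}
\quad(\alpha\in\Delta).
\]
These functions have period $2\pi i$ and a simple pole with residue $1$ at $0$, and
\begin{equation}\tag{5.1}
g_0(u+2\pi i\tau)=g_0(u)-1,\qquad
g_\alpha(u+2\pi i\tau)=e^{\alpha(\xi)}g_\alpha(u).
\end{equation}
Let $\mathcal K_\alpha$ be the $\mathcal R$--span of $g_\alpha,g_\alpha',\dots$, and
$\mathcal K_0$ that of $1,g_0',g_0'',\dots$. For $f=\sum f_nu^n$ and $x\in\g$ write
$x[f]=\sum f_nx(n)$.

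A \emph{one-point function} is a linear map $\varphi:\Nk\to\mathcal R$, extended
$\mathcal R$--linearly, such that
\begin{equation}\tag{5.2}
\varphi(x[f]v)=0,\qquad\varphi(h[g_0]v)=\partial_h\varphi(v)
\end{equation}
for $v\in\Nk$, $h\in\h=\g_0$, $x\in\g_\alpha$, $f\in\mathcal K_\alpha$ and
$\alpha\in\Delta\cup\{0\}$. The first lemma is a form of Zhu's recursion \cite{Z}.

\begin{st}{Lemma 1}
There are differential operators $D_v$ in $\xi$, linear in $v\in\Nk$, such that the
one-point functions are exactly the maps $v\mapsto D_v\psi$, $\psi\in\mathcal R$.
Their coefficients have period $1$ in $\tau$, and on $\Omega$ they are convergent
power series in the $e^{-\alpha_i}$. There is a linear automorphism $A$ of $\Nk$
with $AN^1=N^1$ such that
\[
D_v\ch M_\nu=\tr_{M_\nu}Y(Av,1)e^\xi q^{L_0}.
\]
\end{st}

\begin{proof}
The operator $x[g_\alpha^{(m)}]$ is $(-1)^mm!\,x(-m-1)$ plus nonnegative modes. By
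induction on the conformal weight, (5.2) gives $\varphi(v)=D_v\varphi(\mathbf1)$
for operators $D_v$ independent of $\varphi$. The claims about their coefficients
follow from the product formula for $\vartheta$.

Let $A$ be induced by the change of coordinate $t\mapsto\log(1+t)$, with
$A\mathbf1=\mathbf1$. It preserves the unique maximal submodule $N^1$. Let
$\varphi(v)$ be the trace in the statement, taken as a formal series, and put
$Y=Y(Av,1)$, $\mathsf G=e^\xi q^{L_0}$.

Let $f$ be $1$ or some $g_\alpha^{(m)}$, and put $y=e^u$. Then $f$ is a power series
in the $e^{-\alpha_i}$ with coefficients in $\C[y^{\pm1},(y-1)^{-1}]$. Expanding the
coefficients at $y=\infty$ and at $y=0$ gives $\sum a_ny^n$ and $\sum a'_ny^n$.
These are the Laurent series of $f$ in $1<|y|<|q|^{-1}$ and in $|q|<|y|<1$. For
$x\in\g_\alpha$, the Jacobi identity and cyclicity of the trace give
\[
\varphi(x[f]v)=\sum_n\big(a_n\tr x(n)Y\mathsf G-a'_n\tr Yx(n)\mathsf G\big)
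=\sum_n\big(e^{\alpha(\xi)}q^{-n}a_n-a'_n\big)\tr Yx(n)\mathsf G .
\]
By (5.1) the last bracket is $0$ for $f\in\mathcal K_\alpha$, and it is
$\delta_{n,0}$ for $\alpha=0$, $f=g_0$. So the trace satisfies (5.2) and equals
$D_v\ch M_\nu$.

Finally, for $\varphi(v)=D_v\psi$ the conditions (5.2) are linear differential
equations in $\xi$ for $\psi$. They hold for all $e^{(\nu,\xi)}/\Pi$, so they hold
identically.
\end{proof}

Call $\Theta\in\mathcal R$ a \emph{solution} if $D_v(\Theta/\Pi)=0$ for all
$v\in N^1$. Multiplication by a function of $\tau$ preserves solutions.

\begin{st}{Lemma 2}
$\Theta$ is a solution if and only if
$\Theta^\sharp=e^{-\kappa(\xi,\xi)/4\pi i\tau}\Theta(-1/\tau,\xi/\tau)$ is one.
\end{st}

\begin{proof}
Denote the substitution $(\tau,\xi)\mapsto(-1/\tau,\xi/\tau)$ by a superscript $S$.
The classical formula $\vartheta^S(u)=\tau^{-1}e^{\tau u^2/4\pi i}\vartheta(\tau u)$
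gives
\begin{gather*}
g_\alpha^S(u)=\tau e^{-\alpha(\xi)u/2\pi i}g_\alpha(\tau u),\qquad
g_0^S(u)=\tau g_0(\tau u)+\frac{\tau u}{2\pi i},\\
\Pi^S=\tau^{-|\Delta_+|}e^{h^\vee(\xi,\xi)/4\pi i\tau}\Pi .
\end{gather*}
Let $\varphi(v)=D_v(\Theta/\Pi)$, and extend $\varphi^S(v)=\varphi(v)^S$ by
$\mathcal R$--linearity. Put
\[
\mathsf B=\tau^{-L_0}\exp\Big(-\frac{\xi(1)}{2\pi i\tau}\Big),\qquad
\varphi^\sharp(v)=e^{-k(\xi,\xi)/4\pi i\tau}\varphi^S(\mathsf Bv).
\]
For $x\in\g_\alpha$ and $f\in\mathcal K_\alpha$ we have
$\mathsf Bx[f]\mathsf B^{-1}=x[e^{-\alpha(\xi)u/2\pi i}f(\tau u)]$, and the function
in brackets lies in $\mathcal K_\alpha^S$. So $\varphi^\sharp$ satisfies the first
condition in (5.2). Next,
\[
\mathsf Bh[g_0]\mathsf B^{-1}=\frac{h[g_0^S]}{\tau}-\frac{h(1)}{2\pi i}
-\frac{k(\xi,h)}{2\pi i\tau},\qquad
\partial_h\mathsf B=-\frac{h(1)}{2\pi i}\mathsf B .
\]
In $\varphi^\sharp(h[g_0]v)$ these three terms give the derivatives of $\varphi^S$,
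of $\mathsf B$ and of the exponential factor. So the second condition holds as well.

Thus $\varphi^\sharp$ is the one-point function with
$\varphi^\sharp(\mathbf1)=\tau^{|\Delta_+|}\Theta^\sharp/\Pi$. Since $\mathsf B$ is
invertible on $\mathcal R\otimes N^1$, it vanishes on $N^1$ if and only if $\varphi$
does.
\end{proof}

\begin{st}{Lemma 3}
Let $c\in\F$ be supported on finitely many cosets of $P$ and grow at most
exponentially. Then $\Theta_c=\sum c(\nu)E_\nu$ is a solution if and only if
$c\in\F(X_k)$.
\end{st}

\begin{proof}
The series converges since $\kappa>0$. On $\Omega$, up to a factor depending on
$\tau$, the function $D_v(\Theta_c/\Pi)$ is the absolutely convergent series of
exponentials $\sum c(\nu)D_v\ch M_\nu$. At a point of $\Omega$ only finitely many of
the exponentials exceed a given positive bound in absolute value. Looking at the
dominant terms along rays, we see that the sum vanishes if and only if all its
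coefficients do. By additivity of traces, the formal series equals
\[
\sum_\nu c(b_\nu)\tr_{L_\nu}Y(Av,1)e^\xi q^{L_0}.
\]
For $v\in N^1$ the terms with $\nu\in X_k$ are zero. This proves one implication.

If $c\notin\F(X_k)$, choose among the $\nu\notin X_k$ with $c(b_\nu)\ne0$ one with
maximal highest weight. By Lemma 3.1 the coefficient of this weight is nonzero for
some $v\in N^1$.
\end{proof}

\begin{st}{Proposition 4}
Let $\nu_1,\dots,\nu_r\in\h^*$ be distinct modulo $\kappa Q^\vee$. Let $p_j$ be
polynomials on $\h^*$ of degree at most $n$, with components $\bar p_j$ of degree
$n$. Let $c$ equal $p_j$ on $\nu_j+\kappa Q^\vee$, and let $c'$ equal
$\sum_j\bar p_j\chi_{\nu_j}$ on $P$, both functions being zero elsewhere. If
$c\in\F(X_k)$, then $c'\in\F(X_k)$. For $n=0$ the converse also holds.
\end{st}

\begin{proof}
Since $\kappa$ is rational, Lemma 3 applies to $c$ and $c'$. We have
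$\Theta_c=\sum_jp_j(\partial)\theta_j$, where
$\theta_j=\sum_{\beta\in Q^\vee}E_{\nu_j+\kappa\beta}$. Put
$\eta_j=\nu_j/\kappa-\xi/2\pi i$. Poisson summation gives
\[
\theta_j^\sharp=\sum_{\beta\in Q^\vee}
e^{-\pi i\kappa(\beta+\eta_j,\beta+\eta_j)/\tau}
=C(\tau)\sum_{\mu\in P}\chi_{\nu_j}(\mu)E_\mu ,
\]
with $C(\tau)\ne0$ independent of $j$. Also
$(\partial_h\Theta)^\sharp=(\tau\partial_h+\kappa(\xi,h)/2\pi i)\Theta^\sharp$.
Therefore
\[
\Theta_c^\sharp=C(\tau)\sum_{m=0}^n\tau^m\Theta_m,\qquad\Theta_n=\Theta_{c'},
\]
where the $\Theta_m$ have a common integer period in $\tau$. The operators $D_v$ are
periodic in $\tau$ and contain no $\partial_\tau$. So $\Theta_c^\sharp$ is a
solution if and only if every $\Theta_m$ is. Now apply Lemmas 2 and 3.
\end{proof}

\section{The main result}

Fix $\nu$. Let $U$ be a finite dimensional $W_\nu$--module of functions on $B_\nu$
on which $Q^*_\nu$ acts unipotently. On each coset $\mu+Q^*_\nu\subset B_\nu$, a
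function $c\in U$ agrees with a unique polynomial $p_\mu$ on $\h^*$ that is constant
along $(Q^*_\nu)^\perp$. Let $U_n$ be the submodule where all $\deg p_\mu\le n$. For
$c\in U_n$ put
\[
\Phi_n(c)=\sum_{\mu\in B_\nu/Q^*_\nu}\bar p_\mu\,\chi_\mu ,
\]
where $\bar p_\mu$ is the component of degree $n$. This is a function on $P$.

\begin{st}{Lemma 1}
\begin{enumerate}
\item $\Phi_n$ embeds $U_n/U_{n-1}$, as a $\overline W_\nu$--module, into the
generalized $s_\nu^{-1}$--eigenspace of $Q^*$ in the space of functions on $P$. The
image generates a finite dimensional $W_0$--module.
\item If $U\subset\F(X_k)$, then $\Phi_n(U_n)\subset\F(X_k)$.
\item If $c\in U_0$ and $\Phi_0(c)\in\F(X_k)$, then $c\in\F(X_k)$.
\end{enumerate}
\end{st}

\begin{proof}
By (1.1) the characters $\chi_\mu$ in the sum are distinct. They all restrict to
$s_\nu$, because $B_\nu\subset\nu+Q$ and $Q^*\subset\kappa Q^\vee$. An element of
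$W_\nu$ acts on the $\chi_\mu$ and the $\bar p_\mu$ through its linear part. This
gives (1).

Let $\tilde c$ equal $p_\mu$ on $\mu+\kappa Q^\vee$ for $\mu\in B_\nu$, and zero
elsewhere. For $\beta\in\kappa Q^\vee$, its restriction to the linkage class
$B_\nu+\beta$ is the translate of the function $c^\beta(\mu)=p_\mu(\mu+\beta)$ on
$B_\nu$. Now $c^\beta$ depends polynomially on the projection of $\beta$ to the span
of $Q^*_\nu$, and it lies in $U$ for $\beta\in Q^*_\nu$. So it lies in $U$ for all
$\beta$. As $X_k$ is stable, $U\subset\F(X_k)$ implies $\tilde c\in\F(X_k)$.
Conversely, $\tilde c\in\F(X_k)$ implies $c\in\F(X_k)$ by restriction. Now (2) and
(3) follow from Proposition 5.4.
\end{proof}

\begin{st}{Lemma 2}
If $\nu\in X_k$, then $\OO_k\subset\overline{\OO(\nu)}$.
\end{st}

\begin{proof}
The space $\F(X_k\cap B_\nu)$ is dual to the quotient of $\C[B_\nu]$ by the span of
the $b_\mu$, $\mu\notin X_k$. This quotient is cyclic, and by Lemma 2.5(1) it has the
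left cell module of $w_\nu$ as a subquotient. Apply Lemma 2.4 and dualize, noting
that representations of Weyl groups are self-dual. We get a module $U\subset\F(X_k)$
as above with a composition factor $E$ attached to the cell of $w_\nu$. By Theorem
2.2(4) for $H_\nu$, we have $\OO_E=\mathbf o(\nu)$.

By Lemma 1, some finite dimensional $W_0$--submodule of $\F(X_k\cap P)$ contains $E$
in its generalized $s_\nu^{-1}$--eigenspace. So does one of its composition factors
$E'$. Since $Q^*$ acts semisimply on $E'$, this factor is a quotient of
$I(s_\nu^{-1},E)$. Hence $E'$ is attached to the cell $\bc$ with
$\OO_\bc=\OO(\nu)$.

By Theorem 4.3 and Lemma 2.5(2), $\I_{\bc_k}$ kills $\F(X_k\cap P)$, and so it kills
$E'$. Thus $\bc_k\le_{LR}\bc$, and Theorem 2.2(2) applies.
\end{proof}

\begin{st}{Lemma 3}
Let $\nu$ be dominant. Then $\dim\OO(\nu)\le\dim\OO_k$, and equality implies
$\nu\in X_k$.
\end{st}

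\begin{proof}
The left cell module of $w_\nu$ is a quotient of $\C[B_\nu]$. By Lemma 2.4 it has a
simple quotient $E$ trivial on translations. We have $C_yE=0$ unless
$y\ge_{LR}w_\nu$, and $C_{w_\nu}$ does not kill the image of $[\nu]$. So $E$ is
attached to the cell of $w_\nu$, and $\OO_E=\mathbf o(\nu)$.

Take $U=U_0=E^*$ and $0\ne c\in U$. Let $\bc\subset W_0$ be the cell with
$\OO_\bc=\OO(\nu)$. The space $\Phi_0(U)$ generates a quotient of
$I(s_\nu^{-1},E)$, so $\I_\bc$ kills the nonzero function $\Phi_0(c)$. By Lemma
2.5(2) and Theorem 4.3, every $\mu$ with $\Phi_0(c)(b_\mu)\ne0$ satisfies
\[
a(\bc_k)\le a(w_\mu)\le a(\bc).
\]
This proves the inequality. In the case of equality all these $\mu$ lie in $X_k$.
Then $c\in\F(X_k)$ by Lemma 1(3). So $B_\nu$ meets $X_k$, and $\nu\in X_k$ by Lemma
2.5(1).
\end{proof}

\begin{st}{Theorem 4}
Let $\g$ be simple and $k+h^\vee\in\Q_{>0}$.
\begin{enumerate}
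\item The irreducible $\Lk$--modules in the category $\cO$ are exactly the $L_\nu$
with $\OO(\nu)=\OO_k$. For every other $\nu\in\h^*$ we have
$\dim\OO(\nu)<\dim\OO_k$.
\item If $k$ is admissible, every $\Lk$--module in $\cO$ is completely reducible.
If $k$ is not admissible, $\Lk$ has a reducible highest weight module.
\end{enumerate}
\end{st}

\begin{proof}
(1) Since $w_\nu\le_Lw_{\nu^+}$, we have
$\mathbf o(\nu)\subset\overline{\mathbf o(\nu^+)}$. By Lemma 3,
\[
\dim\OO(\nu)\le\dim\OO(\nu^+)\le\dim\OO_k .
\]
If $\nu\in X_k$, Lemma 2 now gives $\OO(\nu)=\OO_k$.

Conversely, let $\dim\OO(\nu)=\dim\OO_k$. Then $\OO(\nu)=\OO(\nu^+)$, and
$\nu^+\in X_k$ by Lemma 3. For $e\in\Lie H_\nu$, taking $s_\nu$--invariants gives
$[\Lie G^*,e]\cap\Lie H_\nu=[\Lie H_\nu,e]$. So each $H_\nu$--orbit in
$\OO(\nu)\cap\Lie H_\nu$ is open there, and therefore
$\mathbf o(\nu)=\mathbf o(\nu^+)$. By Theorem 2.1(1),
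\begin{equation}\tag{6.1}
w_\nu\sim_Lw_{\nu^+},
\end{equation}
and Lemma 2.5(1) gives $\nu\in X_k$.

(2) The first statement is the theorem of \cite{Ar}, which we recover as follows.
For admissible $k$ the orbit $\OO_k$ is regular. Then $\OO(\nu)=\OO_k$ means
$s_\nu=1$ and $w_\nu=1$. Such highest weights are admissible, and a module in $\cO$
with admissible subquotients is completely reducible \cite[Theorem 4.1]{KW}.

Now assume that all highest weight $\Lk$--modules are irreducible, and let
$\nu\in X_k$ be dominant. If $\langle\nu,\alpha_i^\vee\rangle\in\Z_{>0}$, then
$r_ic_\nu=-c_\nu$. Otherwise $r_i\nu$ is dominant and $Z_iL_\nu=0$. By Lemma 3.2,
$T_iL_\nu$ is then a nonzero quotient of $M_{r_i\nu}$ and an $\Lk$--module. So it
equals $L_{r_i\nu}$, and $r_ic_\nu=c_{r_i\nu}$.

Thus $\hW$ permutes the lines $\C c_\nu$ with $\nu\in X_k$ dominant. A linkage class
has only one dominant element, so $W_0$ preserves $\C c_{\rho^+}$. This means that
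$\{w_{\rho^+}\}$ is a left cell, and (6.1) gives $\rho=\rho^+$. None of
$r_1,\dots,r_\ell$ fixes $\rho$, so $w_\rho$ is $1$ or the remaining simple
reflection $r$ of $W_0$. But $\{r\}$ is not a left cell, since $r'r\sim_Lr$ for a
simple reflection $r'$ not commuting with $r$. Hence $w_\rho=1$, and $k$ is
admissible.
\end{proof}

\noindent\textbf{Remark.} If $k+h^\vee\notin\Q_{\ge0}$, then $\Nk$ is simple
\cite{GK}. All highest weight modules of level $k$ are then $\Lk$--modules,
including the reducible ones. So both questions are answered at every noncritical
level.

\medskip
Formula (6.1) and Lemma 2.5(1) give the next corollary. For the class $B_\rho$ it
is the parametrization conjectured in \cite{SYZ}.

\begin{st}{Corollary 5}
If $B_\nu$ meets $X_k$, then $X_k\cap B_\nu=\{w\nu^+\mid w\sim_Lw_{\nu^+}\}$.
\end{st}

\begin{st}{Corollary 6}
The set $X_k$ is finite if and only if $\OO_k$ is distinguished.
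\end{st}

\begin{proof}
If $\OO_k$ is not distinguished, then $X_k\cap B_\rho$ is infinite by Theorem
2.2(3). Let $\OO_k$ be distinguished and $\nu\in X_k$. Then $H_\nu$ is semisimple
and $\mathbf o(\nu)$ is distinguished, so $X_k\cap B_\nu$ is finite. There are
finitely many possibilities for $Q^*_\nu$, and each has finite index in the lattice
$\{\mu\mid(\mu,Q^*_\nu)\subset\kappa\Z\}$, which contains $\nu$. So finitely many
linkage classes occur.
\end{proof}

This may be compared with the criterion for quasi-lisse levels in \cite{ADS}. We
finish with the first level $n-\frac32$ not covered by \cite{A} or \cite{Ar}.

\begin{st}{Corollary 7}
For $\g=sp_{2\ell}$, $\ell\ge3$, the vertex operator algebra $L(-\frac32\Lambda_0)$
has exactly $16\ell^2-8\ell+4$ irreducible modules in the category $\cO$.
\end{st}

\begin{proof}
Put $p=2\ell-1$ and $\nu=\sum\nu_i\epsilon_i$. Here $\Delta^*=p\Delta$, and $\OO_k$
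is the subregular orbit $[2\ell-2,2]$ of $sp_{2\ell}$. Its reductive centralizer in
$G^*$ has order $2$. So $\nu\in X_k$ in exactly two cases: $s_\nu=1$ and
$a(w_\nu)=1$, or $H_\nu$ has type $C_{\ell-1}\times C_1$ and $w_\nu=1$.

In the first case $\nu$ lies in $P$ or in $P+\frac p2(1,\dots,1)$, and translation
shows that the two cosets contribute equally. The dominant elements of $P$ are
given by nonnegative integers $n_0=p-\nu_1-\nu_2$, $n_i=\nu_i-\nu_{i+1}$,
$n_\ell=\nu_\ell$ with
\[
n_0+n_1+2(n_2+\dots+n_\ell)=p .
\]
Some label vanishes, and we need exactly one, say $n_j$, to vanish. There is one
such solution for each of $j=0,1$, and there are two for each $j\ge2$. The left
cell of the $j$-th simple reflection consists of the elements with a unique reduced
expression, ending in this reflection \cite{L0}. It has $2\ell+1$ elements for
$j<\ell$ and $\ell+2$ for $j=\ell$. So each coset contributes
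$(2\ell-2)(2\ell+1)+2(\ell+2)=4\ell^2+2$.

In the second case $\nu\in(\frac12\Z)^\ell$, and exactly one coordinate differs from
the others modulo $\Z$. This gives $2\ell$ cosets of $P$. In each of them the open
alcoves for $C_{\ell-1}$ and $C_1$ contain $2$ and $p-1$ weights. The total is
$2(4\ell^2+2)+4\ell(2\ell-2)$.
\end{proof}

For $G_2$ at level $-2$ the same count gives $8+6+6$ modules, from $H_\nu$ of types
$G_2$, $A_2$ and $A_1\times A_1$. This agrees with the $20$ modules found in
\cite{ADFLM}.

\begin{thebibliography}{ADFLM}
\bibitem[A]{A} D. Adamovi\'c, \emph{Some rational vertex algebras}, Glas. Mat. 29
(1994), 25--40.
\bibitem[ADS]{ADS} D. Adamovi\'c, X. Dai, K. Sun, \emph{Classification of
quasi-lisse simple affine vertex algebras}, arXiv:2611.12723.
\bibitem[AM]{AM} D. Adamovi\'c, A. Milas, \emph{Vertex operator algebras associated
to modular invariant representations for $A_1^{(1)}$}, Math. Res. Lett. 2 (1995).
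\bibitem[APV]{APV} D. Adamovi\'c, O. Per\v se, I. Vukorepa, \emph{A method for
describing the maximal ideal in universal affine vertex algebras at non-admissible
levels}, arXiv:2402.14722.
\bibitem[AS]{AS} H. H. Andersen, C. Stroppel, \emph{Twisting functors on $\cO$},
Represent. Theory 7 (2003).
\bibitem[Ar]{Ar} T. Arakawa, \emph{Rationality of admissible affine vertex algebras
in the category $\cO$}, Duke Math. J. 165 (2016).
\bibitem[ADFLM]{ADFLM} T. Arakawa, X. Dai, J. Fasquel, B. Li, A. Moreau, \emph{On
some simple orbifold affine VOAs at non-admissible level arising from rank one 4D
SCFTs}, arXiv:2403.04472.
\bibitem[AEL]{AEL} T. Arakawa, J. van Ekeren, H. Li, \emph{Modular invariance of
characters of quasi-lisse vertex algebras}, arXiv:2605.29921.
\bibitem[ArM]{ArM} T. Arakawa, A. Moreau, \emph{Joseph ideals and lisse minimal
$W$-algebras}, J. Inst. Math. Jussieu 17 (2018).
\bibitem[B]{B} R. Bezrukavnikov, \emph{Perverse sheaves on affine flags and
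nilpotent cone of the Langlands dual group}, Israel J. Math. 170 (2009).
\bibitem[BO]{BO} R. Bezrukavnikov, V. Ostrik, \emph{On tensor categories attached to
cells in affine Weyl groups II}, Adv. Stud. Pure Math. 40 (2004);
arXiv:math/0102220.
\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang, J. Lepowsky, \emph{On axiomatic
approaches to vertex operator algebras and modules}, Mem. Amer. Math. Soc. 104
(1993).
\bibitem[GK]{GK} M. Gorelik, V. Kac, \emph{On simplicity of vacuum modules}, Adv.
Math. 211 (2007).
\bibitem[Ja]{Ja} M. Jain, \emph{Grothendieck group of the level $-1$ type $D$: gaps
in Jin's proof and a complete proof}, arXiv:2608.20648.
\bibitem[Ji]{Ji} S. Jin, \emph{Subregular affine cells and the level $-1$ vertex
algebra of type $D$}, arXiv:2608.11997.
\bibitem[JSW]{JSW} C. Jiang, J. Song, T. Wu, \emph{Maximal ideals of universal
affine vertex algebras}, arXiv:2612.10317.
\bibitem[KW]{KW} V. Kac, M. Wakimoto, \emph{Classification of modular invariant
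representations of affine algebras}, Adv. Ser. Math. Phys. 7 (1989).
\bibitem[KT]{KT} M. Kashiwara, T. Tanisaki, \emph{Characters of irreducible modules
with non-critical highest weights over affine Lie algebras}, in: Representations
and quantizations (Shanghai, 1998), 2000.
\bibitem[Ka]{Ka} S. Kato, \emph{A realization of irreducible representations of
affine Weyl groups}, Indag. Math. 45 (1983).
\bibitem[Li]{Li} H. Li, \emph{The physics superselection principle in vertex
operator algebra theory}, J. Algebra 196 (1997).
\bibitem[L0]{L0} G. Lusztig, \emph{Some examples of square integrable
representations of semisimple $p$-adic groups}, Trans. Amer. Math. Soc. 277 (1983).
\bibitem[L]{L} G. Lusztig, \emph{Cells in affine Weyl groups} I, Adv. Stud. Pure
Math. 6 (1985); II, J. Algebra 109 (1987); III, IV, J. Fac. Sci. Univ. Tokyo 34
(1987), 36 (1989).
\bibitem[LX]{LX} G. Lusztig, N. Xi, \emph{Canonical left cells in affine Weyl
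groups}, Adv. Math. 72 (1988).
\bibitem[PW]{PW} Y. Pan, Y. Wang, \emph{Flavored modular differential equations},
arXiv:2306.10569.
\bibitem[SYZ]{SYZ} P. Shan, W. Yan, Q. Zhao, \emph{Affine vertex algebras and an
affine analog of Barbasch--Vogan's construction}, arXiv:2608.00428.
\bibitem[So]{So} W. Soergel, \emph{Kategorie $\cO$, perverse Garben und Moduln
\"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. 3 (1990).
\bibitem[V]{V} D. Vogan, \emph{Ordering of the primitive spectrum of a semisimple
Lie algebra}, Math. Ann. 248 (1980).
\bibitem[Z]{Z} Y. Zhu, \emph{Modular invariance of characters of vertex operator
algebras}, J. Amer. Math. Soc. 9 (1996).
\end{thebibliography}
\end{document}
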